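# The Atiyah–Floer conjecture for homology spheres, with mod 2 coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be an integral homology 3-sphere with a Heegaard splitting of genus at least three. We count holomorphic strips in the smooth part of the $SU(2)$ character variety of the Heegaard surface, with boundary on the two handlebody Lagrangians. After a small Hamiltonian perturbation, this count defines a chain complex over $\mathbb F_2$ that is isomorphic to Floer's instanton complex of $Y$. The proof uses no adiabatic limit. Holomorphic strips correspond exactly to instantons with Lagrangian boundary conditions whose slices are all stable bundles, and generically every instanton of index at most two has this property.

## 1. Introduction

Let $Y=H\cup_\Sigma H'$ be a Heegaard splitting of genus $g$ of an integral homology sphere. Orient $\Sigma$ as $\partial H$ and fix a metric on it. Put $G=SU(2)$.

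The moduli space of flat $G$-connections on $\Sigma$ is a singular symplectic space, and the handlebodies define two singular Lagrangians in it. Atiyah [At] and Floer conjectured that their Lagrangian Floer homology is the instanton homology $I_*(Y)$ of [Fl]. Because of the singularities, defining the Lagrangian side is part of the conjecture.

We use the most literal definition. Let $M^*$ be the noncompact Kähler manifold of irreducible flat connections on $\Sigma$, with complex structure $J$. Let $L,L'\subset M^*$ consist of the connections that extend flatly over $H$ and $H'$. Put $S=\mathbb R\times[0,1]$.

Suppose that a Lagrangian $\tilde L$ meets $L'$ transversally. A *strip from $x$ to $y$* is a smooth map $u:S\to M^*$ with
$$\partial_su+J\partial_tu=0,\qquad u(s,0)\in\tilde L,\qquad u(s,1)\in L',$$
that converges uniformly to $x,y\in\tilde L\cap L'$ as $s\to-\infty,+\infty$. Its Maslov index $\mu(u)$ is the index of the linearized operator $D_u$. It is *regular* if $D_u$ is onto.

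**Theorem 1.** *Let $g\ge3$. There are arbitrarily $C^\infty$-small, compactly supported Hamiltonian deformations $\tilde L$ of $L$ that meet $L'$ transversally in a finite set $I$ and have the following properties.*

1. *Every strip between distinct points is regular. There is a function $\mathrm{gr}:I\to\mathbb Z/8$ with $\mu(u)\equiv \mathrm{gr}(x)-\mathrm{gr}(y)$ for every strip $u$ from $x$ to $y$.*
2. *The number $n(x,y)$ of strips of index one from $x$ to $y$, modulo translation, is finite.*
3. *The operator $\partial x=\sum_y n(x,y)\,y$ on $\mathbb F_2\langle I\rangle$ satisfies $\partial^2=0$.*
4. *This complex is isomorphic to an instanton Floer complex of $Y$. In particular, as relatively $\mathbb Z/8$-graded vector spaces,*
$$HF_*(\tilde L,L';M^*)\cong I_*(Y;\mathbb F_2).$$

The deformations come from a dense set of small holonomy perturbations, described in §3. By part 4, the homology does not depend on the choice within this set, on the metric, or on the splitting. Every homology sphere has splittings of genus at least three. We do not treat integer coefficients, genus two, or naturality under cobordisms.

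### Previous results

Taubes [Ta] proved the equality of Euler characteristics. The analogue of the conjecture for nontrivial $SO(3)$-bundles, where the moduli spaces are smooth, was proved by Dostoglou–Salamon [DS] for mapping tori and by Daemi–Fukaya–Lipyanskiy [DFL] for admissible splittings. The latter result includes framed instanton homology, and Wuebben [Wu] treats the corresponding cobordism maps.

For the trivial bundle, Manolescu–Woodward [MaW] and Daemi–Fukaya [DF] proposed replacements for the symplectic side using extended moduli spaces. The original statement for homology spheres is recorded as open in [TC], from July 2026.

Salamon [Sa] proposed to pass through an instanton homology of $[0,1]\times\Sigma$ with Lagrangian boundary conditions. Its analysis begins with Wehrheim's paper [W1] and continues in [W2, MrW]. The group was constructed by Salamon–Wehrheim [SW]. The program then calls for two isomorphisms [W3]: one with $I_*(Y)$, and one with a symplectic group that had not been defined.

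According to [Wu, §1], Salamon and Wehrheim have obtained the first, "open–closed", isomorphism. I have not seen their argument. Section 6 proves the version needed here, for a perturbed handlebody, and I claim no priority for that step. **The new results are the construction of the symplectic side and the second isomorphism** (§§3–5).

### Method

An instanton on $S\times\Sigma$ is a holomorphic family of bundles on $\Sigma$. If all these bundles are stable, it defines a strip. Donaldson's solution of the Dirichlet problem [D2] shows that this correspondence is bijective (§4). Analogues for finite-dimensional quotients appear in work of Venugopalan [Ve] and Woodward [Wo].

Non-stable bundles have real codimension at least $2g-2$, so instantons of small index should avoid them. The difficulty is transversality. The usual perturbations of the equation destroy its holomorphic interpretation, so we may perturb only the boundary condition, as Oh [Oh] did for discs. That requires an injective boundary arc. We show that a trajectory with no such arc produces a complex curve invariant under the Schwarz reflections in both Lagrangians. A small-divisor argument in the style of Cremer [Cr] excludes these curves generically.

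## 2. Conventions and quoted results

All bundles are trivial. We put $\langle\xi,\eta\rangle=-\operatorname{tr}\xi\eta$ and $\Delta=d^*d$. The trivial connection is $\theta$, and $h^0(a)$ is the dimension of the stabilizer of $a$. Fix $p>4$. A subscript $\delta$ on a Sobolev space denotes the weight $e^{\delta|s|}$, with $\delta>0$ small.

**Holonomy perturbations** [SW, §2 and Appendix D]. Take embeddings of $S^1\times D^2$ in the interior of a 3-manifold $Z$ that agree near $\{0\}\times D^2$. Let $\rho(q,A)\in G^N$ be the holonomies along the loops through $q\in D^2$. Let $f$ be a conjugation-invariant function on $D^2\times G^N$ that vanishes near $\partial D^2$. Put
$$h_f(A)=\int_{D^2}f(q,\rho(q,A))\,dq,\qquad dh_f(A)\alpha=\int_Z\langle X_f(A)\wedge\alpha\rangle .$$
Then $d_AX_f(A)=0$, and
$$\|X_f(A)\|_\infty\le c\|f\|_{C^1},\qquad \|dX_f(A)\alpha\|_{L^2}\le c\|f\|_{C^2}\|\alpha\|_{L^2}.\tag{2.1}$$
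A *critical point* is a solution of $F_a+X_f(a)=0$ that satisfies the given boundary condition. Write $\mathsf d_a=d_a+dX_f(a)$. Let $h^1(a)$ be the dimension of $\ker\mathsf d_a/\operatorname{im}d_a$, with the linearized boundary condition imposed. We call $a$ *nondegenerate* if $h^1(a)=0$.

**Lagrangians.** A gauge-invariant set $\mathcal L$ of flat connections on $\Sigma$ satisfies conditions (L1) and (L2) of [SW, §2] if its based holonomies form an isotropic submanifold of $G^{2g}$ diffeomorphic to $G^g$. Condition (L3) says that $\theta$ is nondegenerate and is the only reducible critical point.

**Instantons.** Our 4-manifolds have cylindrical ends, and their boundary components are copies of $\mathbb R\times\Sigma$. An *instanton* is a solution of $(F_{\mathbb A}+X)^+=0$, where $X$ is the perturbation term, with boundary slices in the given Lagrangians and finite energy $\frac12\|F_{\mathbb A}+X\|^2_{L^2}$.

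Suppose that an instanton converges exponentially to a critical point $a$ on each end. Its deformation complex $E^0\to E^1\to E^2$ is as follows.

- $E^0$ consists of the 0-forms that on each end are $s$-independent up to $W^{2,p}_\delta$.
- $E^1$ consists of the 1-forms that satisfy the linearized boundary condition and on each end equal an element of $\ker\mathsf d_a$ up to $W^{1,p}_\delta$.
- $E^2$ consists of the self-dual forms of class $L^p_\delta$.

Put $\operatorname{ind}\mathbb A=\dim H^1-\dim H^0-\dim H^2$, and call $\mathbb A$ *regular* if $H^2=0$. Equivalently,
$$\operatorname{ind}\mathbb A=\operatorname{ind}\mathcal D_{\mathbb A}+\sum_{\text{ends}}\big(h^1(a)-h^0(a)\big).\tag{2.2}$$
Here $\mathcal D_{\mathbb A}$ is the linearized equation together with the weighted adjoint of $d_{\mathbb A}$. It acts on the $W^{1,p}_\delta$ forms in $E^1$ whose normal component vanishes on the boundary. Formula (2.2) also defines the index of connections that are not solutions.

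We use the following results.

**(F1) Compactness** ([W2], [MrW], [SW, §7]). Solutions of class $W^{1,p}_{loc}$ are gauge equivalent to smooth ones. A sequence of instantons of bounded energy has a subsequence that converges modulo gauge to an instanton, away from finitely many points and boundary slices. At each of these at least a fixed energy $\hbar>0$ is lost. If there are none, the convergence is in $C^\infty_{loc}$.

**(F2) Linear theory** ([SW, §§3, 6 and Appendix E]). The augmented Hessian $(\alpha,\varphi)\mapsto(*\mathsf d_a\alpha-d_a\varphi,-d_a^*\alpha)$, with $\alpha|_\Sigma\in T\mathcal L$ and $*\alpha|_\Sigma=0$, is self-adjoint with compact resolvent. The operator $\mathcal D_{\mathbb A}$ and its adjoint satisfy elliptic estimates and regularity up to the boundary. Hence $\mathcal D_{\mathbb A}$ is Fredholm, with deformation-invariant index, whenever its limiting operators are invertible after conjugation by the weight. Connections satisfying the boundary condition form a Banach manifold with the usual gauge slices.

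**(F3) Floer theory on tubes** ([Fl], [D3], [SW, §§5–11]). Let $Z$ be either $Y$ with a small holonomy perturbation, or $[0,1]\times\Sigma$ with boundary conditions satisfying (L1)–(L3). Suppose that all critical points are nondegenerate. Then instantons converge exponentially on the ends, and sequences of bounded energy subconverge, modulo bubbling, to broken trajectories. For some function $\kappa$ on the critical set, a path from $x$ to $y$ has
$$\operatorname{ind}=\tfrac2{\pi^2}\mathcal E+\kappa(x)-\kappa(y)-h^0(y).\tag{2.3}$$
Here $\mathcal E$ is the drop of the perturbed Chern–Simons functional along the path. It is determined modulo $4\pi^2$ by $x$ and $y$, and for an instanton it is the energy.

Suppose also that all instantons of index at most 7 with at least one irreducible limit are regular. Then there are finitely many index-one instantons between irreducibles modulo translation, and counting them defines a differential. For $Z=Y$ its homology is $I_*(Y)$.

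**(F4) Gluing** ([D3, Chapters 3–4], [SW, §9]). Under concatenation at a nondegenerate critical point $y$, indices add, with the correction $+h^0(y)$. Regular solutions can be glued at an irreducible nondegenerate $y$, and gluing parametrizes all solutions near the broken one. The construction takes place on the neck and uses only bounded right inverses on the two pieces. As usual, we also apply it when one piece is a cobordism.

**(F5) Stable bundles** (Narasimhan–Seshadri; see [D1]). The connections on $\Sigma$ that define stable holomorphic bundles form an open set $\mathcal A^s$. There is a holomorphic principal bundle $\pi:\mathcal A^s\to M^*$ whose group is the complex gauge group modulo $\pm1$. Each fibre contains exactly one unitary gauge orbit of flat connections. A flat connection is stable exactly when it is irreducible. Stable bundles are *simple*, meaning that $(\varphi,\psi)\mapsto d_A\varphi+*d_A\psi$ is injective.

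**(F6) The Dirichlet problem** ([D2, Theorem 1]). A holomorphic bundle over a compact Kähler manifold with nonempty boundary has a unique Hermitian metric with $\Lambda F=0$ and prescribed boundary values. For metrics with $\Lambda F=0$, a two-sided $C^0$ bound on a ball gives bounds on all derivatives on a smaller ball ([BS, Proposition 1]; see [JW, Theorem C.1]).

## 3. The perturbed Lagrangians

Since $Y$ is a homology sphere, $\theta$ is its only reducible flat connection and is isolated. So $L\cap L'$ is compact.

Choose $g$ thickened loops in $H$ that freely generate $\pi_1H$. Choose an invariant function $\chi$ on $G^g$ that vanishes near the reducibles and equals 1 near the holonomies of $L\cap L'$. Let $\beta_m$ be bump functions on $D^2$ converging to the Dirac mass at 0. Let $P_k$ be a basis of the invariant real polynomial functions on $G^g$.

Let $\mathcal P$ be the separable Banach space of sums
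$$f(q,w)=\chi(w)\sum c_{mk}\,\beta_m(q)P_k(w),\qquad \|f\|=\sum C_{mk}|c_{mk}|<\infty .$$
We take the weights $C_{mk}$ so large that the series converges, with all $q$-derivatives, locally uniformly for $w\in SL_2(\mathbb C)^g$.

Let $C_f$ be the set of solutions of $F_a+X_f(a)=0$ on $H$. Let $\mathcal L_f$ be the set of their restrictions to $\Sigma$, and let $L_f\subset M^*$ be the image of its irreducible part. Define $C'$ and $\mathcal L'$ in the same way for $H'$, with no perturbation. Such Lagrangians go back to [Ta, He].

**Lemma 3.1.** *The following hold for small $f\in\mathcal P$.*

(a) *The quotient $N_f$ of $C_f$ by based gauge transformations is a manifold depending smoothly on $f$. The map $\rho(0,\cdot):N_f\to G^g$ is a diffeomorphism, and $T_aC_f=\ker\mathsf d_a$. Restriction to $\Sigma$ embeds $N_f$ equivariantly in $G^{2g}$. The set $\mathcal L_f$ satisfies (L1) and (L2), and it equals $\mathcal L_0$ near the reducibles.*

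(b) *If $a\in C_f$, $\alpha|_\Sigma=0$ and $d_a^*\alpha=0$, then $\|\alpha\|_{W^{1,2}}\le c\|d_a\alpha\|_{L^2}$, with $c$ independent of $a$ and $f$. The same holds with $\mathsf d_a$ in place of $d_a$.*

(c) *The normal variation of $L_f$ in the direction $\dot f$ is, up to a fixed sign, $J\nabla K_{\dot f}$, where $K_{\dot f}=h_{\dot f}|_{C_f}$. These functions are supported in a fixed compact subset of $L_f$. Their $C^\infty$ closure contains $C_c^\infty(U)$ for a neighbourhood $U$ of $L_f\cap L'$ in $L_f$.*

(d) *$L_f$ and $L'$ are real analytic near $L_f\cap L'$.*

*Proof.* Consider the map $(a,\varphi)\mapsto F_a+X_f(a)+*d_a\varphi$ on $W^{1,p}$ fields with $\varphi|_\Sigma=0$. The form $F_a+X_f(a)$ is $d_a$-closed, so it is orthogonal to $*d_a\varphi$. The zeros are therefore the pairs $(a,0)$ with $a\in C_f$.

At $f=0$ and a flat $a$, the derivative is onto by the Hodge decomposition, because $H^2(H;\operatorname{ad}a)=0$. By (2.1) and Uhlenbeck compactness, every element of $C_f$ is close to a flat connection. The implicit function theorem along the compact manifold $N_0=G^g$ now gives the first two sentences of (a).

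Restriction is an embedding for $f=0$ [W1, Lemma 4.6], hence for small $f$. Near the reducibles $X_f$ vanishes, so nothing changes there.

Suppose that $\mathsf d_a\dot a=-X_{\dot f}(a)$ and $\mathsf d_a\alpha=0$. Stokes' theorem and the symmetry of $dX_f$ give
$$\int_\Sigma\langle\dot a\wedge\alpha\rangle=-dh_{\dot f}(a)\alpha .$$
For $\dot f=0$ this is isotropy, which completes (a). In general it is the variation formula in (c).

For $\dot f=\beta_m\chi P_k$, the function $K_{\dot f}$ converges to $(\chi P_k)\circ\rho(0,\cdot)$ in $C^\infty(N_f)$ as $m\to\infty$. Invariant polynomials are dense among invariant smooth functions. This proves (c).

For flat $a$, the estimate in (b) holds because $H^1(H,\Sigma;\operatorname{ad}a)\cong H^2(H;\operatorname{ad}a)^*=0$. It is uniform by compactness, and it persists for small $f$ by (2.1).

Holonomy is an analytic function of a $W^{1,p}$ connection. So $X_f$ is analytic near the flat connections whose holonomy lies in the interior of $\{\chi=1\}$. There the implicit function theorem, applied in a gauge slice, parametrizes the solutions analytically. Composing with restriction to $\Sigma$ and with $\pi$ proves (d) for $L_f$. The same argument applies to $L'$. ∎

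By (c), the path $L_{\tau f}$, $0\le\tau\le1$, is an exact Lagrangian isotopy with compactly supported generating functions. It is therefore induced by a small compactly supported Hamiltonian isotopy of $M^*$.

The boundary condition $\mathcal L_f\times\mathcal L'$ on $[0,1]\times\Sigma$ satisfies (L3), because nothing has changed near the reducibles. By (a), its critical set is $\{\theta\}\cup(L_f\cap L')$. This is also the critical set on $Y$ for the perturbation $h_f$.

If the intersection is transverse, the critical points are nondegenerate in both theories. On $[0,1]\times\Sigma$ this is just the statement $T\mathcal L_f\cap T\mathcal L'=\operatorname{im}d_a$. On $Y$, a solution of $\mathsf d_a\alpha=0$ then has exact restriction to $\Sigma$. After subtracting exact forms, it vanishes on $\Sigma$ and is coclosed on each handlebody, so it is zero by (b).

By (c) and the Sard–Smale theorem, the intersection is transverse for a dense set of small $f$. Fix such an $f_*$ and put $I=L_{f_*}\cap L'$. Define
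$$\mathcal Q=\{f\text{ near }f_*:\ I\subset L_f\}.$$
By (c), $\mathcal Q$ is a submanifold of finite codimension, with tangent space $\{\dot f: dK_{\dot f}=0\text{ on }I\}$. For $f\in\mathcal Q$ the intersection $L_f\cap L'$ is transverse and equals $I$. A dense subspace meets a closed subspace of finite codimension in a dense subset of it. Hence:

$(\ast)$ *Every $K\in C_c^\infty(U)$ with $dK=0$ on $I$ is a $C^\infty$ limit of functions $K_{\dot f}$ with $\dot f\in T_f\mathcal Q$.*

By (d), near each $x\in I$ there are antiholomorphic involutions $\tau_f$ and $\tau'$ with fixed sets $L_f$ and $L'$.

**Lemma 3.2.** *For $f$ in a residual subset $\mathcal Q_0\subset\mathcal Q$, no irreducible germ of a complex curve at a point of $I$ is invariant under both $\tau_f$ and $\tau'$.*

*Proof.* Fix $x\in I$ and put $n=3g-3$. By $(\ast)$, for each $k$ the map sending $f$ to the $k$-jet of $L_f$ at $x$ is a submersion to the manifold of $k$-jets of Lagrangians through $x$. In particular it is open.

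Choose holomorphic coordinates $w_1,\dots,w_n$, unitary at $x=0$, in which $L'=\mathbb R^n$. After a real orthogonal change of coordinates,
$$T_xL_f=\bigoplus_j e^{i\lambda_j}\mathbb R,\qquad 0<\lambda_j<\pi .$$
The $\lambda_j$ are distinct for $f$ in an open dense set. We may therefore work in an open set on which they are distinct and the coordinates depend continuously on $f$. For residual $f$, the numbers $\lambda_1,\dots,\lambda_n,\pi$ are rationally independent.

*Step 1: for such $f$, an invariant germ $C$ is smooth and tangent to an axis.* The holomorphic germ $R=\tau_f\tau'$ preserves $C$ and has eigenvalues $e^{2i\lambda_j}$. There are no resonances, so $R$ is linear in suitable formal coordinates tangent to the given ones.

Let $c:(\mathbb C,0)\to C$ be the normalization. Then $R\circ c=c\circ r$ for a biholomorphic germ $r$. If the formal component $c_j$ is nonzero and has order $m_j$, then $e^{2i\lambda_j}=r'(0)^{m_j}$. By rational independence, only one component is nonzero. The completed local ring of $C$ embeds in that of its normalization and is generated by this component. So $C$ is smooth and tangent to that axis.

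*Step 2: smooth invariant germs are exceptional.* Let $Z_m$ be the set of $f$ that have an invariant germ of the form
$$w_l=\sum_{k\ge2}c_{lk}w_1^k\quad(l\ne1),\qquad |c_{lk}|\le m^k.$$
Invariance is a closed condition on each jet, so $Z_m$ is closed by a diagonal argument. It suffices to show that $Z_m$ has empty interior, since the other axes are treated in the same way.

Invariance under $\tau'$ makes the $c_{lk}$ real. Write $e^{-i\lambda_l}w_l=r_l+iq_l$. Then $L_f$ is a graph $q=\Gamma(r)$ with $\Gamma=O(|r|^2)$. The fixed set of $\tau_f$ in $C$ is an arc in $L_f$, which we parametrize by $r_1$. Comparing coefficients of $r_1^k$ in $q_l=\Gamma_l(r)$ along this arc gives
$$c_{lk}\sin(k\lambda_1-\lambda_l)=\Gamma_{lk}+R_{lk}.\tag{3.1}$$
Here $\Gamma_{lk}$ is the coefficient of $r_1^k$ in $\Gamma_l$. The term $R_{lk}$ depends only on the $(k-1)$-jet of $L_f$ and on the $c_{l'k'}$ with $k'<k$.

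Start from any $f$. By an arbitrarily small change we arrange that:

- $\lambda_1/\pi$ is irrational;
- $\lambda_2\equiv k\lambda_1\pmod\pi$ for some large $k$;
- $\lambda_l\notin\mathbb Z\lambda_1+\mathbb Z\pi$ for $l>2$.

The sines in (3.1) are then nonzero at all orders below $k$. So $R_{2k}$ is determined by the $(k-1)$-jet of $L_f$.

The Hamiltonian $\epsilon r_1^kr_2$ changes $\Gamma_{2k}$ by $\pm\epsilon$ and preserves the $(k-1)$-jet. Since the jet map is open, a further small change of $f$ achieves $\Gamma_{2k}+R_{2k}\ne0$. Then (3.1) has no solution for $l=2$, so the new $f$ is not in $Z_m$. ∎

## 4. Strips are instantons

In §§4–5, instantons live on the Kähler surface $S\times\Sigma$. They solve the unperturbed equation and have boundary conditions $\mathcal L_f$ and $\mathcal L'$, where $f\in\mathcal Q$.

Write $\mathbb A=A+\Phi\,ds+\Psi\,dt$, and call $A(z)$ the *slice* at $z=s+it$. Put
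$$B_s=\partial_sA-d_A\Phi,\qquad B_t=\partial_tA-d_A\Psi .$$
With $*$ now denoting the Hodge star of $\Sigma$, the anti-self-duality equations are
$$B_s+*B_t=0,\tag{4.1}$$
$$F_{st}+*F_A=0.\tag{4.2}$$
The first says $F^{0,2}_{\mathbb A}=0$ and is invariant under complex gauge transformations. The second says $\Lambda F_{\mathbb A}=0$. On $a=\alpha+\varphi\,ds+\psi\,dt$, their linearizations are
$$D_1a=\nabla_s\alpha-d_A\varphi+*(\nabla_t\alpha-d_A\psi),\qquad D_2a=\nabla_s\psi-\nabla_t\varphi+*d_A\alpha .$$

An imaginary infinitesimal gauge transformation acts by $d^c\zeta=*d_A\zeta-\nabla_t\zeta\,ds+\nabla_s\zeta\,dt$. If (4.1) holds, direct calculation gives
$$D_1d_{\mathbb A}\xi=0,\qquad D_1d^c\zeta=0,\qquad D_2d^c\zeta=-\Delta_{\mathbb A}\zeta.\tag{4.3}$$
The Dirichlet spectrum of $\Delta_{\mathbb A}$ lies in $[\pi^2,\infty)$. So its Dirichlet problem is uniquely solvable among exponentially decaying sections.

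Equation (4.1) says that $\partial_sA+*\partial_tA$ is tangent to the complex gauge orbit. Thus $u=\pi\circ A$ is holomorphic wherever the slices are stable.

**Proposition 4.1.** *Let $x,y\in I$. The map $\mathbb A\mapsto\pi\circ A$ is a translation-equivariant bijection from the gauge classes of instantons from $x$ to $y$ with all slices stable to the strips from $x$ to $y$.*

*Proof of injectivity.* Suppose that $\mathbb A$ and $\mathbb A'$ give the same strip. Since $S$ is simply connected, (F5) gives a smooth map $\Theta:S\times\Sigma\to SL_2(\mathbb C)$ carrying each slice of $\mathbb A$ to the corresponding slice of $\mathbb A'$. The slices are simple, so (4.1) determines $\Phi$ and $\Psi$ from $A$. Hence $\Theta\cdot\mathbb A=\mathbb A'$.

Thus $\Theta$ is a holomorphic section of a bundle with $\Lambda F=0$. So $\operatorname{tr}\Theta^*\Theta$ is subharmonic. It is at least 2, with equality exactly where $\Theta$ is unitary.

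On the boundary both slices are flat, so $\Theta$ is unitary there. At each end both families of slices converge, modulo unitary gauge, to the same stable connection. So $\operatorname{tr}\Theta^*\Theta\to2$ at the ends. By the maximum principle $\Theta$ is unitary everywhere.

*Proof of surjectivity.* A strip $u$ converges exponentially with all derivatives [RS]. Lift it to a family $A(z)$ of flat connections, using local sections at $x$ and $y$ on the ends. Choose $\Phi$ and $\Psi$ so that $B_s$ and $B_t$ are harmonic.

The resulting connection $\mathbb A^0$ satisfies (4.1) and the boundary conditions. For some $0<\epsilon<1$, its curvature and all derivatives of the curvature are $O(e^{-\epsilon|s|})$. We solve (4.2) by exhaustion, as in [NR].

Exhaust the interior of $S$ by smooth compact domains $\Omega_j$. By (F6), there is a metric $Q_j$ on $\Omega_j\times\Sigma$ with $\Lambda F=0$ and $Q_j=1$ on the boundary. The function $\log\det Q_j$ is harmonic, so $\det Q_j=1$.

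Let $\sigma\ge0$ be the logarithm of the larger eigenvalue of $Q_j$. We claim that, for $C$ independent of $j$ and for both signs,
$$\sigma\le w_\pm:=C\,t(1-t)e^{\pm\epsilon s}.\tag{4.4}$$
Note that $\Delta w_\pm\ge Ce^{-\epsilon|s|}$.

Suppose that $\sigma-w_\pm$ has a positive maximum. It is attained at an interior point $o$. Choose a local holomorphic section $e$ such that $e(o)$ is a top eigenvector of $Q_j$ and $\nabla_{\mathbb A^0}e(o)=0$. The function $\phi=\log|e|^2_{Q_j}-\log|e|^2$ is at most $\sigma$, with equality at $o$. Hence $\Delta\phi(o)\ge\Delta w_\pm(o)$.

On the other hand, $\log|e|_{Q_j}^2$ is subharmonic, and $|\Delta\log|e|^2|\le c|\Lambda F_{\mathbb A^0}|$ at $o$. So $\Delta\phi(o)\le ce^{-\epsilon|s|}$. This is a contradiction for large $C$, which proves (4.4).

By (F6), a subsequence converges in the interior to a metric $Q$ with $\Lambda F=0$ and
$$|Q-1|\le C\,t(1-t)e^{-\epsilon|s|}.$$
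The equation for $Q$ is semilinear, and it gives $|\Delta_{\mathbb A^0}Q|\le C(|\nabla Q|^2+|\Lambda F_{\mathbb A^0}|)$.

Take a ball whose radius $r$ is a small fixed multiple of $t(1-t)$, and rescale it to unit size. By (F6), $r|\nabla Q|\le C$ there. The preceding inequality is then linear with bounded coefficients, and the interior estimate yields
$$r|\nabla Q|\le C\big(\sup|Q-1|+r^2\sup|\Lambda F_{\mathbb A^0}|\big).$$
Hence $|\nabla Q|+|\Delta_{\mathbb A^0}Q|\le Ce^{-\epsilon|s|}$ up to the boundary, where $Q=1$. The $W^{2,p}$ and Schauder estimates for the Dirichlet problem show that $Q$ is smooth on $S\times\Sigma$. They also show that $Q-1$ decays exponentially with all derivatives.

Therefore $\mathbb A=Q^{1/2}\cdot\mathbb A^0$ is an instanton. It has the same boundary slices and limits as $\mathbb A^0$, and $\pi\circ A=u$. ∎

**Proposition 4.2.** *If $\mathbb A$ corresponds to $u$, then $H^1(\mathbb A)\cong\ker D_u$ and $H^2(\mathbb A)\cong\operatorname{coker}D_u$. In particular $\operatorname{ind}\mathbb A=\mu(u)$.*

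*Proof.* All fields in this proof are smooth and decay exponentially. Write $T\mathcal L$ for the linearized condition on either boundary component. For a solution of (4.1), define
$$\mathcal K=\frac{\{a: D_1a=0,\ \alpha|_{\partial S}\in T\mathcal L\}}{\{d_{\mathbb A}\xi+d^c\zeta:\ \zeta|_{\partial S}=0\}},$$
$$\mathcal K'=\{\beta: d_A\beta=d_A^*\beta=0,\ \nabla_s\beta=*\nabla_t\beta,\ \beta|_{\partial S}\in T\mathcal L\},$$
where $\beta$ is a family of 1-forms on $\Sigma$.

For an instanton, (4.3) and the Dirichlet problem give a unique $\zeta$ with $D_2(a+d^c\zeta)=0$. This shows $H^1\cong\mathcal K$.

The dual of $H^2$ consists of the pairs $(\beta,b)$ that annihilate the image of $(D_1,D_2)$. Testing with $d^c\zeta$ gives $b=0$. The remaining conditions say exactly that $\beta\in\mathcal K'$.

In complex terms, $D_1a=0$ says $\bar\partial_{\mathbb A}a^{0,1}=0$, and the denominator of $\mathcal K$ consists of the forms $\bar\partial_{\mathbb A}(\xi+i\zeta)$. The equations in $\mathcal K'$ say that $dz\wedge\beta^{1,0}$ is holomorphic. So both spaces are preserved by complex gauge transformations that equal 1 on the boundary. We may therefore compute them at $\mathbb A^0$.

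There $u^*TM^*$ is the bundle of harmonic forms, and $D_u=\Pi(\nabla_s+*\nabla_t)$, where $\Pi$ is harmonic projection. Decompose $\alpha=\Pi\alpha+d_A\xi+*d_A\zeta$ on each slice. On the boundary $\alpha$ is closed, so $\zeta=0$ there. Each class in $\mathcal K$ thus has a unique representative with $\alpha$ harmonic. For this representative, $D_1a=0$ says $D_u\alpha=0$ and determines $\varphi$ and $\psi$. Hence $\mathcal K\cong\ker D_u$.

By (4.1), the operator $\nabla_s+*\nabla_t$ preserves $\operatorname{im}d_A\oplus*\operatorname{im}d_A$. Its adjoint therefore preserves harmonic forms, and $\mathcal K'=\ker D_u^*$. ∎

## 5. Transversality and stability

For an instanton, let $\gamma(s)$ be the gauge class of $A(s,0)$. It may be reducible for some $s$.

**Lemma 5.1.** *Let $f\in\mathcal Q_0$, and let $\mathbb A$ be an instanton with distinct limits. Then there is an open set $O\Subset U\setminus I$ such that $\gamma^{-1}(O)$ is a nonempty bounded interval $T$ on which $\gamma$ is an embedding. We can take $T$ arbitrarily far out on one end, with all slices over $T\times[0,1]$ stable.*

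*Proof.* One limit is irreducible. Say it is the limit $x$ at $+\infty$; the other case is symmetric.

Suppose $\gamma(s')=x$. Then $u=\pi\circ A$ is defined near $(s',0)$, and it extends holomorphically across the boundary by reflection in $L_f$. Consequently the interior of $\gamma^{-1}(x)$ is closed in $\mathbb R$. Since the limits differ, this interior is empty. So $\gamma^{-1}(x)$ is discrete.

The map $u$ is also defined on a half-strip $[s_1,\infty)\times[0,1]$, and it is nonconstant there. By [RS], in coordinates at $x$,
$$\gamma(s)=e^{-cs}v+O(e^{-c's}),\qquad v\ne0,\quad c'>c>0,$$
and likewise for the derivatives. After increasing $s_1$, the curve $\gamma$ is therefore an embedding on $[s_1,\infty)$, and its distance to $x$ is strictly decreasing.

The set $\gamma^{-1}(x)$ is now finite. Near $x$, the closure $\Xi$ of $\gamma((-\infty,s_1])$ is therefore contained in a finite, possibly empty, union $C$ of complex curve germs. These are the images of the holomorphic extensions above.

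If there are arbitrarily large $s$ with $\gamma(s)\notin\Xi$, a small neighbourhood of such a point serves as $O$.

Otherwise $\gamma(s)\in C$ for all large $s$. The holomorphic functions defining $C$, composed with $u$, then vanish on a boundary ray and hence identically. So the end of $u$ lies in $C$, and indeed in one irreducible component $C_1$. Both $C_1\cap L_f$ and $C_1\cap L'$ accumulate at $x$. Distinct irreducible germs meet only at $x$, so $\tau_fC_1=C_1=\tau'C_1$. This contradicts Lemma 3.2. ∎

### The universal problem

We now let $f$ vary in $\mathcal Q$. Fix $f_0\in\mathcal Q$. For $f$ near $f_0$ and $A\in\mathcal L_{f_0}$, there is a unique small $V_f(A)\in *T_A\mathcal L_{f_0}$ with $A+V_f(A)\in\mathcal L_f$. At irreducible $A$ this is the finite-dimensional implicit function theorem in the Coulomb chart of $M^*$. Near the reducibles, and over $I$, we have $V_f=0$.

The map $V_f$ is gauge equivariant. In the bundle charts of [W1, Lemma 4.3], it is therefore a smooth map from the $L^p$ completion of $\mathcal L_{f_0}$ to the $W^{1,p}$ forms on $\Sigma$.

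For a connection of class $W^{1,p}_\delta$ with boundary condition $\mathcal L_{f_0}$, the path $s\mapsto V_f(A(s,0))$ thus lies in $W^{1-1/p,p}_\delta(\mathbb R;W^{1,p}(\Sigma))$. This is contained in the trace space of $W^{1,p}_\delta(S\times\Sigma)$. Adding a bounded linear extension of this path identifies the configuration spaces for $f_0$ and $f$, smoothly in $f$.

So the instanton equation is a smooth Fredholm problem with parameter $f$. Its linearization is
$$\mathbf D=(D_1,D_2):\mathcal T\to L^p_\delta .$$
Here $\mathcal T$ consists of the pairs $(a,\dot f)\in W^{1,p}_\delta\times T_f\mathcal Q$ with
$$\alpha(s,0)\in\pm*\nabla K_{\dot f}(\gamma(s))+T\mathcal L_f,\qquad \alpha(s,1)\in T\mathcal L'.\tag{5.1}$$
The gradient is represented by a harmonic form. Put $\mathfrak h_z=\ker d_{A(z)}\cap\ker d_{A(z)}^*$.

**Lemma 5.2.** *Let $f$ and $\mathbb A$ be as in Lemma 5.1.*

(a) *$\mathbf D$ is onto.*

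(b) *Let $z_0\in S$ and $\nu\in\mathfrak h_{z_0}$, with $\nu\in T\mathcal L$ if $z_0\in\partial S$. Suppose that $\nu$ is orthogonal to $B_t(z_0)$, and to $\alpha(z_0)$ for all $(a,\dot f)\in\ker\mathbf D$. Then $\nu=0$.*

*Proof.* The range of $\mathbf D$ is closed. In case (b), the bounded functional $\langle\nu,\alpha(z_0)\rangle$ therefore factors through $\mathbf D$. So there is $(\beta,b)\in L^{p'}_{-\delta}$, with $p'$ the conjugate exponent, such that
$$\int_{S\times\Sigma}\langle\beta,D_1a\rangle+\langle b,D_2a\rangle=\langle\nu,\alpha(z_0)\rangle\qquad\text{for all }(a,\dot f)\in\mathcal T.\tag{5.2}$$
In case (a), a cokernel element satisfies (5.2) with $\nu=0$. In both cases it suffices to show $(\beta,b)=0$, since $\nu$ is an admissible value of $\alpha(z_0)$.

The translation vector $\iota_{\partial_s}F_{\mathbb A}$ lies in $\ker\mathbf D$. So $\nu$ is orthogonal to $B_s(z_0)$, as well as to $*B_s(z_0)=B_t(z_0)$.

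*Step 1: $b=0$.* Test with $a=d^c\zeta$, where $\zeta$ vanishes on the boundary and $\Delta_{\mathbb A}\zeta$ is an arbitrary compactly supported section. The right side of (5.2) vanishes because $\nu\in\mathfrak h_{z_0}$. By (4.3), $b=0$.

Testing with $\varphi$ and $\psi$ now shows that $\beta(z)\in\mathfrak h_z$ almost everywhere. Moreover $dz\wedge\beta^{1,0}$ is weakly holomorphic, hence holomorphic, on $(\operatorname{int}S\setminus\{z_0\})\times\Sigma$.

*Step 2: $\beta$ is orthogonal to $B_s$ on each slice.* Let complex numbers act on 1-forms on $\Sigma$ through $i=*$. Let $v:S\to\mathbb C$ be smooth, compactly supported, and real on $\partial S$. Test with $\alpha=vB_s$. The right side of (5.2) again vanishes.

Since $D_1\iota_{\partial_s}F_{\mathbb A}=0$, the form $(\nabla_s+*\nabla_t)B_s$ is orthogonal to $\mathfrak h_z$. We obtain
$$\operatorname{Re}\int_S\omega\,(\partial_s+i\partial_t)v=0,\qquad \omega=\langle\beta,B_s\rangle_{L^2(\Sigma)}-i\langle\beta,*B_s\rangle_{L^2(\Sigma)}.$$
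So $\omega$ is weakly holomorphic with real boundary values. It is integrable on $S$, because $B_s$ decays faster than $e^{-\delta|s|}$.

By reflection, $\omega$ extends to an entire function of period $2i$. It tends to zero as $|s|\to\infty$ by the mean value property. Hence $\omega=0$.

*Step 3: $\beta$ vanishes on a boundary interval.* Choose $O$ and $T$ as in Lemma 5.1, with $z_0\notin\overline T\times[0,1]$. Over $T\times[0,1]$ the slices are stable, so the spaces $\mathfrak h_z$ form a smooth bundle of finite rank.

By (5.2), $\beta$ is there a weak solution of the adjoint of a finite-dimensional Cauchy–Riemann problem with totally real boundary conditions. So it is smooth up to the boundary, and $\beta(s,0)\in T_{\gamma(s)}L_f$ [MS, Appendix C].

By $(\ast)$ and continuity, (5.2) remains true when $K_{\dot f}$ in (5.1) is replaced by any $K\in C_c^\infty(O)$. For such $K$ we may take $a$ supported over $T\times[0,1)$. Integration by parts gives
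$$\int_T dK\big(\beta(s,0)\big)\,ds=0.$$
Take $K$ vanishing on the arc $\gamma(T)$, with arbitrary compactly supported normal derivative. It follows that $\beta(s,0)$ is a multiple of $\gamma'(s)$. But $\gamma'$ is the harmonic part of $B_s$, so Step 2 gives $\beta(s,0)\perp\gamma'(s)$. Thus $\beta=0$ on $T\times\{0\}$.

*Step 4: conclusion.* Boundary uniqueness for Cauchy–Riemann equations gives $\beta=0$ over $T\times[0,1]$. The identity theorem, applied to $dz\wedge\beta^{1,0}$, gives $\beta=0$ almost everywhere. ∎

**Proposition 5.3.** *For residual $f\in\mathcal Q$, every instanton with distinct limits is regular. If its index is at most $2g-4$, then all its slices are stable.*

*Proof.* We apply the Sard–Smale theorem to countably many universal problems. In each we use the open part of the zero set on which the linearization is onto. Lemma 5.2 will show that this part contains all solutions with $f\in\mathcal Q_0$. We then choose $f\in\mathcal Q_0$ to be a regular value of all the projections to $\mathcal Q$.

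For the instanton equation itself, Lemma 5.2(a) gives regularity. It remains to exclude a non-stable slice. By translation we may assume that it lies over $s=0$.

*Boundary slices.* These are flat, so they are non-stable exactly when they are reducible. Near the reducibles the Lagrangians do not depend on $f$. In the based quotient $G^g$ of either Lagrangian, the reducibles form finitely many invariant submanifolds of dimension at most $g+2$. Their codimension is thus at least $2g-2$.

The tangent space of this quotient, modulo the $G$-orbit, is $T\mathcal L\cap\mathfrak h_{z_0}$. It is orthogonal to $B_t(z_0)\in *T\mathcal L$. By Lemma 5.2(b), evaluation at $z_0$ is transverse to those submanifolds. So reducible boundary slices do not occur when $\operatorname{ind}\mathbb A<2g-2$.

*Interior slices.* A non-stable bundle $E$ has a holomorphic line subbundle $\ell$ of degree $k\ge0$. Consider the tuples $(f,\mathbb A,t,\ell)$ in which $0<t<1$ and $\ell\in W^{2,p}(\Sigma,\mathbb{CP}^1)$ is a subbundle of degree $k$ that is holomorphic for $A(0,t)$. By interior regularity in a gauge slice, $A(0,t)$ depends smoothly on $(f,\mathbb A,t)$.

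The linearization of the holomorphicity condition in $\ell$ is the $\bar\partial$-operator of $\operatorname{Hom}(\ell,E/\ell)=\ell^{-2}$. Its real index is $2(1-g-2k)$, and its cokernel is $H^1(\Sigma;\ell^{-2})$. Variations of the slice map to this cokernel through the natural surjection
$$H^1(\Sigma;\operatorname{End}_0E)\to H^1(\Sigma;\ell^{-2}).$$
The source of this map is $\mathfrak h_{z_0}$, where $z_0=(0,t)$. By Lemma 5.2(b), the variations coming from $\ker\mathbf D$ and from $t$ span it.

So the universal problem is transverse. For a regular value $f$, its solutions form a manifold of dimension
$$\operatorname{ind}\mathbb A+1+2(1-g-2k)\le\operatorname{ind}\mathbb A-(2g-3).$$
This is negative when $\operatorname{ind}\mathbb A\le2g-4$. ∎

From now on, fix $f$ as in Proposition 5.3. By (2.3), an instanton from an irreducible point to itself either is constant, and then regular, or has index at least 8. So (F3) defines a chain complex $C_*([0,1]\times\Sigma,\mathcal L_f\times\mathcal L')$ with no further perturbation.

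Since $g\ge3$, all instantons of index at most two between points of $I$ have stable slices. Propositions 4.1 and 4.2 now give the following.

**Theorem 5.4.** *Every strip between distinct points of $I$ is regular. In indices at most two, strips and instantons between points of $I$ are in index-preserving bijection. Hence the numbers $n(x,y)$ are finite, and*
$$(\mathbb F_2\langle I\rangle,\partial)=C_*([0,1]\times\Sigma,\mathcal L_f\times\mathcal L').$$

## 6. Closing up the handlebodies

On $Y$ we use the perturbation $h_f+\mathfrak p$. Here $\mathfrak p$ is a small holonomy perturbation that vanishes near the critical points and makes the trajectories regular [D3, Chapter 5; KM, §3]. Let $C_*(Y)$ be the resulting Floer complex. It is generated by $I$.

**Theorem 6.1.** *For small $\mathfrak p$, there is an isomorphism of relatively graded complexes $C_*(Y)\cong C_*([0,1]\times\Sigma,\mathcal L_f\times\mathcal L')$.*

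We count instantons on a cobordism and show that the resulting map is triangular. This pattern of argument is familiar from [LL, DFL].

### The cobordism

Write $Y=H\cup([-1,2]\times\Sigma)\cup H'$. Use a product metric on the neck and on collars of the handlebodies that are disjoint from the loops. Let
$$\Omega\subset(1,\infty)\times\big((-1,0)\cup(1,2)\big)$$
be the union of two half-strips of full width with smoothly rounded tips, invariant under positive translation. Put
$$W=(\mathbb R\times Y)\setminus(\Omega\times\Sigma).$$
Change the planar metric near the tips so that it is a product near the boundary.

The manifold $W$ has an incoming end $Y$ and outgoing ends $H$, $[0,1]\times\Sigma$ and $H'$. It has two boundary components, on which we impose $\mathcal L_f$ and $\mathcal L'$. We use the perturbation $h_f$ on all of $\mathbb R\times H$. We add a small perturbation $\mathfrak p_s$ on the incoming end, equal to $\mathfrak p$ for $s\le-3$ and to zero for $s\ge-1$.

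The critical sets on the handlebody ends are $C_f$ and $C'$. At all their points $h^1-h^0=3g-3$. These ends are degenerate, so they need a separate argument.

**Lemma 6.2.** (a) *There are $\epsilon_0,\delta_0>0$ with the following property. An instanton of energy at most $\epsilon_0$ on $[s_0,\infty)\times H$ converges, in temporal gauge, to a point of $C_f$. For $s\ge s_0+1$, the distance to the limit in $C^k$ is at most $c_ke^{-\delta_0(s-s_0)}$, with uniform constants. The same holds for $H'$.*

(b) *For a single small $\delta$, the operator $\mathcal D_{\mathbb A}$ on $W$ is Fredholm for all limits in $C_f\times C'$.*

*Proof.* (a) Let $A$ satisfy the boundary condition and be $C^\infty$-close to $C_f$. By Lemma 3.1(a), restriction $C_f\to\mathcal L_f$ has local sections. So $A=a+\alpha$ with $a\in C_f$, $\alpha$ small and $\alpha|_\Sigma=0$. Changing $a$ by a gauge transformation equal to 1 on $\Sigma$, we arrange $d_a^*\alpha=0$.

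By Lemma 3.1(b), (2.1), and the smallness of $f$ and $\alpha$,
$$\|\alpha\|_{W^{1,2}}\le c\|F_A+X_f(A)\|_{L^2}.$$
Let $CS_f$ be the perturbed Chern–Simons functional. It is constant on $C_f$. Integrating its differential along $a+\tau\alpha$ gives
$$|CS_f(A)-CS_f(C_f)|\le c\|\alpha\|^2_{W^{1,2}}\le c'\|F_A+X_f(A)\|_{L^2}^2 .$$

If $\epsilon_0$ is small, (F1) shows that $A(s)$ is this close to $C_f$ for all $s\ge s_0+1$. It also gives uniform bounds on all covariant derivatives of the curvature. The energy $e(s)$ on $[s,\infty)\times H$ equals $CS_f(A(s))-CS_f(C_f)$, so $e\le-c'e'$. Hence $e$ decays exponentially. Interpolation with the uniform bounds gives exponential decay of $\partial_sA$ in every $C^k$.

(b) Conjugate by the weight. The limiting operator then splits into two parts.

On $\operatorname{im}d_a\oplus\Omega^0$ it is $\begin{pmatrix}-\delta&-d_a\\-d_a^*&\delta\end{pmatrix}$, whose eigenvalues have modulus at least $\delta$.

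On coclosed forms it is $*\mathsf d_a-\delta$. Given $\alpha$ with $\alpha|_\Sigma\in T\mathcal L_f$, we can subtract an element of $\ker\mathsf d_a$ so that Lemma 3.1(b) applies. Thus
$$\operatorname{dist}_{L^2}(\alpha,\ker\mathsf d_a)\le c\|\mathsf d_a\alpha\|_{L^2}.$$
So the nonzero eigenvalues of $*\mathsf d_a$ are bounded away from zero, uniformly in $a$. Now apply (F2). ∎

**Lemma 6.3.** *Take $\mathfrak p_s=0$. The constant instanton on $W$ given by a critical point $x$ on $Y$ has $H^1=H^2=0$. Its index is $-h^0(x)$.*

*Proof.* Choose a gauge in which $x$ is pulled back from $\Sigma$ on the neck. Let $\mathbf d$ be the linearization of $F+X_f$, so that
$$\mathbf d(\alpha+\varphi\,ds)=ds\wedge(\partial_s\alpha-d_x\varphi)+\mathsf d_x\alpha .$$
For $a\in E^1$, Stokes' theorem and the symmetry of $dX_f$ give
$$\int_W\langle\mathbf da\wedge\mathbf da\rangle=0.\tag{6.1}$$
The terms on $\partial W$ vanish because the boundary slices of $a$ lie in a fixed isotropic space of closed forms. The terms at infinity vanish because the limits of $a$ lie in $\ker\mathsf d_x$.

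Suppose $(\mathbf da)^+=0$. Then $\mathbf da=0$ by (6.1). Since $x$ is nondegenerate, we can subtract an exact form so that $a$ tends to zero on the incoming end. Since $W$ is invariant under negative translation, integration from $s=-\infty$ also removes the $ds$ component. Then $\partial_s\alpha=0$, so $a=0$. Thus $H^1=0$.

Now let a self-dual form $\eta\in L^{p'}_{-\delta}$ annihilate the image of $E^1$. It is smooth by (F2). Write $\eta=ds\wedge\eta_1+\eta_2$. The adjoint equation gives $\partial_s\eta_2=\mathsf d_x\eta_1$. The adjoint boundary condition says that $\eta$ restricts on $\partial W$ to $d\sigma\wedge\beta$, where $\sigma$ is arc length and $\beta(\sigma)\in T\mathcal L$.

On each end, expansion in eigenvectors shows that $\eta$ converges exponentially to $ds\wedge\beta_\infty+*\beta_\infty$, with $\beta_\infty\in\ker\mathsf d_x$. Testing against a form asymptotic to $\beta_\infty$ shows that $\beta_\infty=0$.

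Put $\alpha=\int_{-\infty}^s\eta_1\,ds$. Then $\mathbf d\alpha=\eta$, and on each end $\alpha$ converges to an element of $\ker\mathsf d_x$. On a handlebody end this limit is tangent to $C_f$ or $C'$, so it restricts into $T\mathcal L$.

Along each component of $\partial W$, the $\sigma$-derivative of $\alpha|_\Sigma$ is $\beta$ plus an exact form, so it lies in $T\mathcal L$. Each component runs out along a handlebody end. Hence $\alpha$ satisfies the boundary condition everywhere, and $\alpha\in E^1$. Now (6.1) gives $\|\eta\|^2=0$. ∎

Consider a connection on $W$ that satisfies the boundary conditions and converges exponentially to critical points. Let its limits be $x$ on $Y$, $y$ on $[0,1]\times\Sigma$, and $a$ on $H$. Put
$$\mathcal E=-\tfrac12\int_W\langle F\wedge F\rangle+h_f(x)-h_f(a).$$
By Stokes' theorem and the Lagrangian condition, $\mathcal E$ is invariant under deformations, including those that move the handlebody limits. The energy of an instanton differs from $\mathcal E$ by at most
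$$\epsilon:=\int\sup|\partial_s\mathfrak p_s|\,ds .$$

**Lemma 6.4.** *Formula (2.3) holds on $W$ and on $S\times\Sigma$ with the function $\kappa$ of $Y$. In both cases $\mathcal E\equiv CS_f(x)-CS_f(y)\pmod{4\pi^2}$, with the critical values taken on $Y$.*

*Proof.* Choose a gauge in which $y$ is pulled back from a connection $B$ on $\Sigma$. Each boundary component of $W$ gives a path in its Lagrangian, from $B$ to the restriction of the handlebody limit.

Contract these paths to $B$, and lift the motion of their free endpoints to $C_f$ and $C'$. This is possible by Lemma 3.1(a) and the extension of paths of gauge transformations. The remaining constraints on the connection are affine, so the deformation extends over $W$.

After a further deformation by gauge transformations equal to 1 on $\Sigma$, the three outgoing limits are restrictions of one critical point on $Y$, which represents $y$. Linear interpolation then makes the connection constant for $s\ge0$.

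The result is a path from $x$ to $y$ on $Y$, followed by the constant instanton. The index has not changed, by Lemma 6.2(b), and neither has $\mathcal E$. The claim for $W$ now follows from (F3), (F4) and Lemma 6.3.

For a path on $[0,1]\times\Sigma$, concatenate the constant instanton on $W$ with it and apply the claim for $W$. ∎

**Lemma 6.5.** *For a generic small choice of $\mathfrak p_s$ on $-2<s<-1$, the following holds. Every instanton on $W$ with $(x,y)\ne(\theta,\theta)$ has nonnegative index. If its index is at most one, then it is regular and both its handlebody limits are irreducible.*

*Proof.* We first show that the restrictions to $\{s\}\times Y$ are irreducible for $s<0$. If one is reducible, all are, by unique continuation on the tube. Then $x=\theta$.

On the part of the neck and collars with $s>-1$, the equation is unperturbed and the metric is Kähler. So the slices there form a holomorphic family of bundles over a connected surface. The non-simple members form an analytic subset, which in this case has interior. Hence all members are non-simple. This forces $y=\theta$, contrary to assumption.

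Modulo gauge, $C_f$ and $C'$ are each covered by countably many smooth families. These are slices of dimension $3g-3$ through irreducible points, and $g$-dimensional families of diagonal flat connections.

For each pair of families, consider the instantons with limits in them, modulo gauge transformations tending to 1 on the handlebody ends. By Lemma 6.2 and (2.2), this is a Fredholm problem. Its index is $\operatorname{ind}\mathbb A$ if both families are irreducible, and at most $\operatorname{ind}\mathbb A-(2g-3)$ otherwise.

Let $\mathfrak p_s$ vary in a Banach space of holonomy perturbations with coefficients supported in $-2<s<-1$, as in [KM, §3]. At an irreducible connection, holonomy functions separate tangent vectors modulo gauge. So an element $\eta$ of the universal cokernel vanishes on $(-2,-1)\times Y$.

By Agmon–Nirenberg unique continuation [SW, Appendix C], $\eta$ vanishes for all $s\le0$. By Aronszajn's theorem, it vanishes throughout the connected unperturbed region. What remains is supported in the interior of $\mathbb R\times H$. Extend it by zero to $\mathbb R\times Y$ and apply the Agmon–Nirenberg theorem again. This gives $\eta=0$.

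The Sard–Smale theorem now makes all these problems regular. The lemma follows because $2g-3\ge3$. ∎

*Proof of Theorem 6.1.* Choose the perturbations so small that $4\epsilon$ is less than $\hbar$, $\epsilon_0$, $4\pi^2$, and all nonzero numbers $\frac{\pi^2}2|\kappa(x)-\kappa(y)|$.

For $x,y\in I$, let $\mathcal M_d(x,y)$ be the space of instantons on $W$ of index $d$, with arbitrary handlebody limits, modulo all gauge transformations. For $d\le1$ it is a $d$-manifold, by Lemmas 6.2 and 6.5.

*Compactness.* Take a sequence in $\mathcal M_d(x,y)$ with $d\le1$. Its energy is bounded by Lemma 6.4. By (F1) and (F3), a subsequence converges modulo bubbling to an instanton $\mathbb A_\infty$ on $W$, together with chains of nonconstant trajectories on the two nondegenerate ends.

The values of $\mathcal E$ on the pieces add up to the original value minus $4\pi^2k$, for an integer $k$. The energy lost in bubbles and along the handlebody ends is within $2\epsilon$ of $4\pi^2k$. So $k\ge0$. Let $m$ be the number of junctions at $\theta$. By Lemma 6.4,
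$$d=\operatorname{ind}\mathbb A_\infty+\sum\operatorname{ind}(\text{trajectories})+3m+8k.\tag{6.2}$$

Every nonconstant trajectory has index at least one. This follows from regularity if its limits differ, and from (2.3) if they agree.

If both nondegenerate limits of $\mathbb A_\infty$ are $\theta$, then $\operatorname{ind}\mathbb A_\infty\ge-3$ and $m\ge2$. This contradicts (6.2). So $\operatorname{ind}\mathbb A_\infty\ge0$ by Lemma 6.5, and therefore $m=k=0$.

The lost energy is then at most $2\epsilon$. So there is no bubbling, and Lemma 6.2(a) gives uniform exponential decay on the handlebody ends. The sequence therefore converges there in the weighted norms.

It follows that $\mathcal M_0(x,y)$ is finite. The only noncompactness of $\mathcal M_1(x,y)$ is the breaking off of one index-one trajectory at a point of $I$. By (F4), each such broken solution corresponds to exactly one end. Hence
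$$\mathcal N(x)=\sum_y\#\mathcal M_0(x,y)\,y$$
is a chain map over $\mathbb F_2$. It preserves the relative grading by Lemma 6.4.

*Triangularity.* On $\mathcal M_0(x,y)$ we have $\mathcal E=\frac{\pi^2}2(\kappa(y)-\kappa(x))\ge-\epsilon$. So this space is empty unless $\kappa(y)\ge\kappa(x)$.

Suppose that $\kappa(y)=\kappa(x)$, so the energy is at most $\epsilon$. When $\mathfrak p_s=0$, the solutions satisfy $F+X_f=0$ and are constant in temporal gauge. There is exactly one if $x=y$, and there are none otherwise. That one is regular by Lemma 6.3.

As $\mathfrak p_s\to0$, solutions of energy at most $\epsilon$ can neither bubble nor break, and they decay uniformly on all ends. So they converge in the weighted norms to the constant solution. By the implicit function theorem, the count is unchanged for small $\mathfrak p_s$. Therefore
$$\mathcal N(x)=x+\sum_{\kappa(y)>\kappa(x)}\#\mathcal M_0(x,y)\,y ,$$
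and $\mathcal N$ is an isomorphism. ∎

## 7. Proof of Theorem 1

Take $\tilde L=L_f$, with $f$ as in Proposition 5.3. Such $f$ are dense in a neighbourhood of zero in $\mathcal P$, because $f_*$ was an arbitrary element of a dense set. By §3, $L_f$ is a small compactly supported Hamiltonian deformation of $L$, and it is transverse to $L'$.

Theorem 5.4 gives the regularity in part 1, as well as parts 2 and 3. Proposition 4.2 and Lemma 6.4 give the congruence in part 1, with $\mathrm{gr}$ equal to Floer's grading on $Y$. Finally, Theorems 5.4 and 6.1 give
$$(\mathbb F_2\langle I\rangle,\partial)=C_*([0,1]\times\Sigma,\mathcal L_f\times\mathcal L')\cong C_*(Y),$$
which is part 4. ∎
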